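\documentclass[11pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\ess}{\operatorname{sp}_e}

\begin{document}
\title[On the spectra of composition operators]{On the spectra of composition operators and the Bergman numbers of Koenigs functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum and the essential spectrum of the composition operator $C_\phi$ on the Hardy and weighted Bergman spaces with exponent $1\le p<\infty$, for every holomorphic self-map $\phi$ of the disk which is neither an automorphism nor parabolic of zero hyperbolic step. No univalence or boundary regularity is assumed. The essential spectrum is always a disk. If $\phi$ has an interior fixed point with non-zero multiplier, its radius is given by a Hardy or Bergman number of the Koenigs function. We also find all pairs of radii that can occur on a Hardy and a Bergman space, by means of sectors punctured along a lattice.
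\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a composition operator is expected to be governed by the dynamics of its symbol. This has been confirmed in many cases, but under additional hypotheses such as univalence or regularity up to the boundary. In this paper we remove these hypotheses for three of the four dynamical types of self-maps of the unit disk $\D$.

\medskip

For a Borel function $u\ge0$ on $\D$ and $\alpha>-1$, set
\[
\I_\alpha(u)=\frac{\alpha+1}{\pi}\int_\D u(z)(1-|z|^2)^\alpha dA(z),\qquad
\I_{-1}(u)=\sup_{0<r<1}\frac1{2\pi}\int_0^{2\pi}u(re^{it})dt,
\]
where $dA$ is area measure. For $\alpha\ge-1$ and $p>0$, the space $A^p_\alpha$ consists of the holomorphic functions with $\|f\|^p:=\I_\alpha(|f|^p)<\infty$. It is a weighted Bergman space if $\alpha>-1$, and $A^p_{-1}$ is the Hardy space $H^p$. We write
\[
b_\alpha(f):=\sup\big(\{q>0:\ f\in A^q_\alpha\}\cup\{0\}\big).
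\]
Thus $b_{-1}(f)$ is the Hardy number of $f$, and $\sup_{\alpha>-1}b_\alpha(f)/(\alpha+2)$ is its Bergman number.

A holomorphic map $\phi:\D\to\D$ induces the bounded operator $C_\phi f=f\circ\phi$ on each of these spaces. We denote its spectrum by $\spec(C_\phi)$. Its essential spectrum $\ess(C_\phi)$ is the set of $\lambda$ for which $C_\phi-\lambda$ is not Fredholm. Let $\phi_n$ be the $n$-th iterate of $\phi$, and let $\rho$ be the hyperbolic distance in $\D$. If $\phi$ is not an automorphism, then $\phi_n$ converges to the Denjoy--Wolff point $\tau\in\overline\D$. The map is called elliptic if $\tau\in\D$. If $|\tau|=1$, it is called hyperbolic or parabolic according as the angular derivative $\phi'(\tau)$ is less than or equal to $1$. A parabolic map has zero or positive hyperbolic step according as the limit of $\rho(\phi_n(0),\phi_{n+1}(0))$ is zero or positive.

Nordgren \cite{Nor} studied inner symbols. Kamowitz \cite{Kam} treated non-inner elliptic and hyperbolic symbols that are analytic in a neighborhood of $\overline\D$. In the elliptic case he found that the spectrum on $H^p$ consists of a disk and the powers of $\phi'(\tau)$. Cowen \cite{Cow83} computed the spectral radius on $H^2$ for every symbol. He also showed that hyperbolic symbols have a circularly symmetric spectrum containing an annulus of eigenvalues, and that for parabolic symbols of positive step the unit circle consists of eigenvalues. Cowen and MacCluer \cite{CM94} obtained Kamowitz's description for univalent elliptic symbols on $H^2$, and MacCluer and Saxe \cite{MS} extended their theorem to other Hardy and Bergman spaces. Arbitrary elliptic symbols have been treated on spaces with a supremum norm \cite{Zhe,AL}.

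The problem of finding the spectrum of a general symbol goes back to \cite{Cow83}; see also \cite[Chapter 7]{CMbook} and \cite{CM98}. To our knowledge it has remained open, even on $H^2$, for elliptic maps, for hyperbolic maps, and for parabolic maps of positive step. We solve it in these three cases.

\medskip

Bergman numbers and iteration also meet in a recent paper of Betsakos and Karamanlis \cite{BK}. By a theorem of Contreras, Cruz-Zamorano and Rodr\'iguez-Piazza \cite{CZRP}, the Bergman number of a domain is the rate at which its hyperbolic distance grows near infinity. In \cite{BK} this rate is computed for domains with a lattice of punctures, and it is then used to study the orbits of the self-map of $\D$ that lifts a translation. In our setting, the Bergman number of a linearizing map and the growth of hyperbolic distance along orbits carry the same information. We work with backward orbits. Since our weight $\alpha$ is fixed, all preimages must be counted, and not only the nearest one.

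Suppose that $\phi$ is elliptic. After conjugation by an automorphism, which replaces $C_\phi$ by a similar operator, we have $\phi(0)=0$. For an annulus $K=\{r_1\le|w|\le r_2\}$, where $0<r_1<r_2<1$, define
\begin{equation}\label{Lambda}
\Lambda_\alpha(\phi):=\limsup_{n\to\infty}\bigg(\int_K\ \sum_{\phi_n(z)=w}e^{-(\alpha+2)\rho(0,z)}\,dA(w)\bigg)^{1/n}.
\end{equation}
We shall see that this number lies in $[0,1]$ and does not depend on $K$.

\begin{theorem}\label{T1}
Let $\phi$ be a holomorphic self-map of $\D$ with $\phi(0)=0$ which is not a rotation, and let $\mu=\phi'(0)$. On $A^p_\alpha$, where $1\le p<\infty$ and $\alpha\ge-1$,
\[
\ess(C_\phi)=\big\{\lambda:\ |\lambda|\le\Lambda_\alpha(\phi)^{1/p}\big\},\qquad
\spec(C_\phi)=\ess(C_\phi)\cup\{1,\mu,\mu^2,\dots\}.
\]
\end{theorem}

If $\mu\ne0$, the Koenigs function of $\phi$ is the holomorphic solution of $\sigma\circ\phi=\mu\sigma$ with $\sigma(0)=0$ and $\sigma'(0)=1$.

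\begin{theorem}\label{T2}
If in addition $\mu\neq0$, then $\Lambda_\alpha(\phi)=|\mu|^{b_\alpha(\sigma)}$ for every $\alpha\ge-1$.
\end{theorem}

For $H^2$, the resulting formula for the essential spectral radius is due to Bourdon and Shapiro \cite{BS}, who proved one inequality, and to Poggi-Corradini \cite{PC}, who proved the other. Theorems \ref{T1} and \ref{T2} are proved in Section 3. We use the counting functions of Shapiro \cite{Sha}, and, as in \cite{Kam,CM94}, interpolation along orbits by functions with a zero of high order at the origin. The main new step is Lemma \ref{fred}, which tests the inverse of $\lambda-C_\phi$ on all backward orbits at once.

\medskip

We turn next to a Denjoy--Wolff point on the unit circle.

\begin{theorem}\label{T3}
Let $\phi$ be hyperbolic, or parabolic of positive hyperbolic step, and assume that $\phi$ is not an automorphism. On $A^p_\alpha$, where $1\le p<\infty$ and $\alpha\ge-1$,
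\[
\spec(C_\phi)=\ess(C_\phi)=\big\{\lambda:\ |\lambda|\le\phi'(\tau)^{-(\alpha+2)/p}\big\}.
\]
\end{theorem}

The proof is in Section 4. It begins with Cowen's device \cite{Cow83} of multiplying by exponentials of a linearizing map. We do not treat parabolic maps of zero step. No formula of this kind holds for them, since their spectrum can be a spiral \cite{Cow83}.

\medskip

For a univalent elliptic map, the radius on $H^p$ determines the radius on $A^p_\alpha$; compare \cite{MS}. In Section 5 we use the punctured domains of \cite{BK} to show that in general only an inequality remains.

\begin{theorem}\label{T4}
If $\phi$ is as in Theorem \ref{T1} and $\alpha>-1$, then $\Lambda_\alpha(\phi)\le\Lambda_{-1}(\phi)^{\alpha+2}$ and $\Lambda_\alpha(\phi)<1$. Conversely, if $0\le y\le x\le1$ and $y<1$, there is such a map with
\[
\Lambda_{-1}(\phi)=x\qquad\text{and}\qquad\Lambda_\alpha(\phi)=y^{\alpha+2}\quad\text{for all }\alpha>-1.
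\]
\end{theorem}

\section{Preliminaries}

We fix $1\le p<\infty$ and $\alpha\ge-1$, and write
\[
X=A^p_\alpha,\qquad \I=\I_\alpha,\qquad s=\alpha+2\ge1.
\]
The functional $\I$ is monotone and countably subadditive. Polynomials are dense in the Banach space $X$, point evaluations are locally uniformly bounded, and $\|fg\|\le\|f\|_\infty\|g\|$. The letter $C$ stands for a positive constant which may change from line to line and never depends on the index $n$ of an iterate.

We give $\D$ the hyperbolic density $\lambda_\D(z)=2/(1-|z|^2)$, so that
\[
e^{-\rho(0,z)}=\frac{1-|z|}{1+|z|},\qquad
\varrho(z,w):=\Big|\frac{z-w}{1-\overline wz}\Big|=\tanh\frac{\rho(z,w)}2.
\]
If $D$ is a hyperbolic domain with density $\lambda_D$ and $F:\D\to D$ is holomorphic, the Schwarz--Pick lemma gives $\lambda_D(F)|F'|\le\lambda_\D$, with equality for universal covering maps.

Let $u\ge0$ be continuous and subharmonic in $\D$, with Riesz measure $\nu_u=\Delta u/2\pi$. Integrating Jensen's formula, we obtain
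\begin{equation}\label{jensen}
\I(u)=u(0)+\int_\D\omega\,d\nu_u,\qquad\omega(z):=\I\Big(\log^+\frac{|\cdot|}{|z|}\Big).
\end{equation}
For each $\delta>0$, the three functions $\omega(z)$, $(\log1/|z|)^s$ and $e^{-s\rho(0,z)}$ are comparable on $\{\delta\le|z|<1\}$.

We need two standard results. The first is part of Cowen's model theorem \cite{Cow81}, which builds on work of Valiron and of Pommerenke \cite{Pom}; see also \cite{Aba,CMbook}. Let $\Ha$ be the upper half-plane.

\begin{quoted}\label{TA}
Let $\phi$ be hyperbolic, or parabolic of positive hyperbolic step. There are a holomorphic map $V:\D\to\Ha$ and a domain $U\subset\D$ such that $V$ is univalent on $U$, every orbit of $\phi$ eventually stays in $U$, and $V\circ\phi=V/\phi'(\tau)$ in the hyperbolic case, while $V\circ\phi=V+1$ or $V\circ\phi=V-1$ in the parabolic case.
\end{quoted}

The second consists of a consequence of Littlewood's subordination theorem and a consequence of Julia's lemma; see \cite{Aba,CMbook,Zhu}.

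\begin{quoted}\label{TB}
For every $q>0$ and every holomorphic self-map $\phi$ of $\D$, the norm of $C_\phi$ on $A^q_\alpha$ is at most $\exp\big(s\rho(0,\phi(0))/q\big)$. If the Denjoy--Wolff point $\tau$ lies on the unit circle, then $\rho(0,\phi_n(0))/n\to-\log\phi'(\tau)$.
\end{quoted}

We will also use the fact that the essential spectrum of a bounded operator on $X$ is compact and non-empty.

\section{Proofs of Theorems \ref{T1}, \ref{T2}}

In this section $\phi(0)=0$ and $\phi$ is not a rotation. Theorem \ref{T1} is obvious for $\phi\equiv0$, so we assume that $\phi$ is not constant. By the Schwarz lemma, $|\phi_n(z)|\le|z|$, and
\[
\theta(r):=\max_{|w|\le r}|\phi(w)/w|<1,\qquad0<r<1.
\]
Let $X_m$ be the subspace of functions in $X$ with a zero of order at least $m$ at the origin. It is invariant under $C_\phi$ and has codimension $m$. Counting multiplicities, we define
\[
N_n(w)=\sum_{\phi_n(z)=w}\Big(\log\frac1{|z|}\Big)^s,\qquad M_n(K)=\int_KN_n\,dA,
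\]
where $K=\{r_1\le|w|\le r_2\}$. The right-hand side of \eqref{Lambda} equals
\[
\Lambda(K):=\limsup_{n\to\infty}M_n(K)^{1/n}.
\]
By a change of variables, $M_n(K)$ is the total mass of the measure
\[
dm_{n,K}(z)=\mathbf 1_K(\phi_n(z))\,|\phi_n'(z)|^2\Big(\log\frac1{|z|}\Big)^sdA(z).
\]
These measures satisfy a Carleson estimate uniformly in $n$. The proof uses a well-known device of Uchiyama.

\begin{lemma}\label{carl}
For each $K$ there is a constant $C$ such that $\int|f|^qdm_{n,K}\le C\,\I(|f|^q)$ for all $n\ge0$, all $q>0$ and all holomorphic $f$.
\end{lemma}
\begin{proof}
The function $u=|f|^q\exp(|\phi_n|^2)$ is continuous and subharmonic, and $\I(u)\le e\,\I(|f|^q)$. Off the zeros of $f$,
\[
\Delta u\ge u\,\Delta\log u=4u|\phi_n'|^2\ge4|f|^q|\phi_n'|^2.
\]
Since $m_{n,K}$ is carried by $\{|z|\ge r_1\}$, the conclusion follows from \eqref{jensen}.
\end{proof}

Next we show that the preimages of a single annulus control the preimages of all points closer to the unit circle.

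\begin{lemma}\label{sub}
Let $\delta=(r_1+r_2)/2$. There is a constant $C$ such that
\begin{equation}\label{count}
N_n(w)\le CM_n(K)\Big(\log\frac1{|w|}\Big)^s,\qquad\delta\le|w|<1.
\end{equation}
Moreover, for every continuous subharmonic $u\ge0$ that vanishes on $\{|w|\le\delta\}$,
\begin{equation}\label{pull}
\I(u\circ\phi_n)\le CM_n(K)\,\I(u).
\end{equation}
\end{lemma}
\begin{proof}
For $\delta<r<1$ and $0<|w|<1$, let
\[
H(w)=\bigg(\sum_{\phi_n(z)=w}\Big(\log^+\frac r{|z|}\Big)^s\bigg)^{1/s}.
\]
This function is continuous by Rouch\'e's theorem, and it vanishes for $|w|\ge r$. The map $\phi_n$ has finitely many critical points in $\{|z|\le r\}$. Away from their images, $H$ is locally the $\ell^s$ norm of a finite vector with entries $\log^+(r/|z_j(w)|)$, where the $z_j$ are holomorphic, zero-free branches of $\phi_n^{-1}$. The entries are non-negative and subharmonic, and $s\ge1$, so $H$ is subharmonic there. A finite set is removable for continuous subharmonic functions. Hence $H$ and $H^s$ are subharmonic in $\D\setminus\{0\}$.

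If $|w|=\delta$, the disk with center $w$ and radius $(r_2-r_1)/2$ lies in $K$, and the sub-mean value inequality gives $H(w)^s\le CM_n(K)$. By the maximum principle,
\[
H(w)\le\big(CM_n(K)\big)^{1/s}\,\frac{\log|w|}{\log\delta},\qquad\delta\le|w|<1.
\]
Letting $r\to1$, we obtain \eqref{count}.

The measure $\nu_u$ is carried by $\{|w|\ge\delta\}$, and the Riesz measure of $u\circ\phi_n$ is its pull-back under $\phi_n$. Therefore \eqref{jensen} and \eqref{count} give
\[
\I(u\circ\phi_n)\le C\int N_n\,d\nu_u\le CM_n(K)\int\omega\,d\nu_u=CM_n(K)\,\I(u).\qedhere
\]
\end{proof}

We shall apply \eqref{pull} in particular to
\[
u_K(w):=\frac{\log^+(|w|/\delta)}{\log(r_2/\delta)},
\]
which is bounded and satisfies $u_K(w)\ge1$ for $|w|\ge r_2$.

\begin{lemma}\label{upper}
The number $\Lambda=\Lambda(K)$ does not depend on $K$, and $\Lambda\le1$. If $t>\Lambda$ and $m$ is sufficiently large, there is a constant $C$ such that
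\[
\|f\circ\phi_n\|^p\le Ct^n\|f\|^p,\qquad f\in X_m,\ n\ge0.
\]
\end{lemma}
\begin{proof}
Lemma \ref{carl} with $f=1$ gives $\Lambda(K)\le1$. Fix $K$ and $t>\Lambda(K)$. Let $m$ be so large that $\theta(r_2)^{mp}<t$, and put $e_n=\|\phi_n^m\|^p$. For all $w\in\D$,
\[
|\phi(w)|^{mp}\le\theta(r_2)^{mp}|w|^{mp}+u_K(w).
\]
Composing with $\phi_n$ and using \eqref{pull}, we get $e_{n+1}\le\theta(r_2)^{mp}e_n+CM_n(K)$. Since $M_n(K)\le Ct^n$, it follows that
\begin{equation}\label{en}
e_n\le Ct^n.
\end{equation}
If $K'$ is another annulus, Lemma \ref{carl} with $f=\phi_n^m$ and $q=p$ gives $M_n(K')\le Ce_n$. Hence $\Lambda(K')\le\Lambda(K)$, and equality holds by symmetry.

Now let $f\in X_m$ with $\|f\|=1$. Put $B=\max_{|w|\le\delta}|f(w)|^p\le C$ and $u=(|f|^p-B)^+$. By the Schwarz lemma for $|w|\le\delta$, and trivially for $|w|>\delta$,
\[
|f(w)|^p\le B(|w|/\delta)^{mp}+u(w).
\]
The function $u$ satisfies the hypotheses of Lemma \ref{sub}, and $\I(u)\le1$. Thus \eqref{pull} and \eqref{en} yield $\|f\circ\phi_n\|^p\le Ce_n+CM_n(K)\le Ct^n$.
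\end{proof}

These estimates already identify $\Lambda$ in terms of the Koenigs function.

\begin{proof}[Proof of Theorem \ref{T2}]
Choose $K$ so that $\sigma$ has no zeros on it. If $\phi_n(z)\in K$, then
\[
|\sigma(z)|=|\mu|^{-n}|\sigma(\phi_n(z))|\ge|\mu|^{-n}\min_K|\sigma|.
\]
If $\sigma\in A^q_\alpha$, Lemma \ref{carl} therefore gives $M_n(K)\le C|\mu|^{nq}$, and so $\Lambda\le|\mu|^q$.

Conversely, suppose that $\Lambda<|\mu|^q$. Given $z\in\D$, let $k\ge0$ be the first index with $|\phi_k(z)|\le r_2$. Then $|\sigma(z)|\le C|\mu|^{-k}$, and $u_K(\phi_{k-1}(z))\ge1$ if $k\ge1$. Hence
\[
|\sigma|^q\le C+C\sum_{n\ge0}|\mu|^{-nq}\,u_K\circ\phi_n.
\]
By \eqref{pull}, $\I(|\sigma|^q)\le C+C\sum_n|\mu|^{-nq}M_n(K)<\infty$. Since $\Lambda\le1$, the two implications together give $\Lambda=|\mu|^{b_\alpha(\sigma)}$.
\end{proof}

For Theorem \ref{T1} we need to know that backward orbits move away from the origin at a definite hyperbolic speed. Set $\eta=(1-|\mu|)/4$.

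\begin{lemma}\label{speed}
If $|z|\ge1/2$, then $\rho(0,z)\ge\rho(0,\phi(z))+\eta$.
\end{lemma}
\begin{proof}
Let $r=|z|$. The Schwarz--Pick lemma, applied to $\phi(z)/z$, gives
\[
|\phi(z)|\le r':=r\,\frac{r+|\mu|}{1+|\mu|r}.
\]
Consequently,
\[
\rho(0,z)-\rho(0,\phi(z))\ge\rho(r',r)\ge2\varrho(r',r)=\frac{2r(1-|\mu|)}{1+r+r^2+|\mu|r}\ge\eta.\qedhere
\]
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{fred}
If $0<|\lambda|<1$ and $T=\lambda-C_\phi$ is Fredholm on $X$, then $\Lambda\le|\lambda|^p$.
\end{lemma}
\begin{proof}
Let $\theta=\theta(2/3)$, and consider any $m$ with $\theta^m<|\lambda|$. If $f\in X_m$ and $g=Tf$, then
\[
f=\sum_{k<n}\lambda^{-k-1}g\circ\phi_k+\lambda^{-n}f\circ\phi_n.
\]
For fixed $z$ we have $\phi_n(z)=O(\theta^n)$, so the last term tends to $0$ pointwise. Thus
\begin{equation}\label{series}
f(z)=\sum_{k\ge0}\lambda^{-k-1}g(\phi_k(z)),\qquad z\in\D.
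\end{equation}
In particular, $T$ is injective on $X_m$. Since $X/X_m$ is finite-dimensional, the restriction of $T$ to $X_m$ is Fredholm and has the same index as $T$. Hence $Y_m=T(X_m)$ is closed in $X_m$, and its codimension $d=-\operatorname{ind}T$ does not depend on $m$.

\smallskip
\noindent\textit{Step 1: Choice of constants.}
Let $\epsilon=\eta/(2d+2)$ and consider the disjoint annuli
\[
K_i=\{w:\ 2i\epsilon\le\rho(0,w)-\log3\le(2i+1)\epsilon\},\qquad i=0,\dots,d.
\]
They lie in $\{1/2\le|w|\le2/3\}$. Put
\[
c_0=\prod_{j\ge1}\big(\tanh(j\epsilon/2)\big)^{d+1}>0.
\]
By Lagrange interpolation, there is $c_1>0$ such that
\begin{equation}\label{lagr}
\max_{0\le i\le d}|Q(xw_i)|\ge c_1\|Q\|_\infty
\end{equation}
whenever $1/2\le x\le1$, $w_i\in K_i$, and $Q$ is a polynomial of degree at most $d$. Here $\|Q\|_\infty$ is the supremum on $\D$. Let $c=c_0c_1/2$. We now fix $m$, and then an integer $L\ge1$, so that
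\begin{equation}\label{mL}
\sum_{j\ge1}\Big(\frac{\theta^m}{|\lambda|}\Big)^j\le\frac c4,\qquad\sum_{j>L}|\lambda|^j\le2^{-m}\,\frac c4.
\end{equation}
For $|z|<1$, $|w|\le2/3$ and $0<x<1$ we have $\varrho(xz,xw)\ge x\varrho(z,w)/(1+3(1-x^2))$. We may therefore fix $x\in[1/2,1)$ so that
\begin{equation}\label{dil}
\varrho(xz,xw)\ge2^{-1/((d+1)L)}\varrho(z,w),\qquad|z|<1,\ |w|\le2/3.
\end{equation}

Let $\Pi$ be a bounded projection of $X_m$ onto $Y_m$, and let $f_k\in X_m$ be the solution of $Tf_k=\Pi(z^{m+k})$, for $k\ge0$. The norms $\|f_k\|$ are bounded. Define
\[
\Xi(z)=\sum_{k\ge0}x^k|f_k(z)|.
\]

\smallskip
\noindent\textit{Step 2: A pointwise lower bound.}
We claim that for at least one $i\in\{0,\dots,d\}$,
\begin{equation}\label{claim}
|\lambda|^{n+1}\,\Xi(z)\ge2^{-m-1}c\qquad\text{whenever }n\ge0\text{ and }\phi_n(z)\in K_i.
\end{equation}
Suppose not. For each $i$, choose $z_i$ and $n_i$ that violate \eqref{claim}, and write
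\[
w_{i,j}=\phi_{n_i+j}(z_i),\qquad j\ge-n_i,
\]
so that $w_{i,0}\in K_i$. By Lemma \ref{speed}, $\rho(0,w_{i,-j})\ge\log3+j\eta$ for $1\le j\le n_i$. On the other hand, $\rho(0,w_{l,0})\le\log3+\eta-\epsilon$ for every $l$. Hence
\begin{equation}\label{sep}
\rho(w_{i,-j},w_{l,0})\ge j\epsilon.
\end{equation}
Let $B$ be the finite Blaschke product with zeros $xw_{i,-j}$, where $0\le i\le d$ and $1\le j\le\min\{L,n_i\}$. By \eqref{dil} and \eqref{sep},
\[
|B(xw_{l,0})|\ge c_0/2,\qquad l=0,\dots,d.
\]

The functions
\[
g(w)=w^mQ(xw)B(xw),\qquad\deg Q\le d,
\]
form a subspace of $X_m$ of dimension $d+1$. We can thus choose $Q$ with $\|Q\|_\infty=1$ so that $g\in Y_m$. Let $f\in X_m$ solve $Tf=g$. We have $g=\sum_k\gamma_kx^kw^{m+k}$, where $\gamma_k$ are the Taylor coefficients of $QB$, so $|\gamma_k|\le1$. This series converges in $X$, and $g=\Pi g$. It follows that $f=\sum_k\gamma_kx^kf_k$, and therefore $|f|\le\Xi$.

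By \eqref{lagr}, there is an index $i$ with $|g(w_{i,0})|\ge c|w_{i,0}|^m$. For this index, \eqref{series} reads
\[
\lambda^{n_i+1}f(z_i)=\sum_{j\ge-n_i}\lambda^{-j}g(w_{i,j}).
\]
The terms with $-L\le j\le-1$ vanish. For $j<-L$ we use $|g|\le1$, and for $j\ge1$ we use $|g(w_{i,j})|\le\theta^{jm}|w_{i,0}|^m$. Since $|w_{i,0}|\ge1/2$, \eqref{mL} gives
\[
|\lambda|^{n_i+1}\Xi(z_i)\ge\Big(c-\frac c4\Big)|w_{i,0}|^m-2^{-m}\frac c4\ge2^{-m-1}c.
\]
This contradicts the choice of $z_i$ and $n_i$, and the claim is proved.

\smallskip
\noindent\textit{Step 3: Integration.}
Let $i$ satisfy \eqref{claim}. By Minkowski's inequality and Lemma \ref{carl},
\[
2^{-m-1}c\,|\lambda|^{-n-1}M_n(K_i)^{1/p}\le\Big(\int\Xi^pdm_{n,K_i}\Big)^{1/p}\le C\sum_{k\ge0}x^k\|f_k\|\le C.
\]
Hence $\Lambda=\Lambda(K_i)\le|\lambda|^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that $|\lambda|^p>\Lambda$. By Lemma \ref{upper}, $\lambda-C_\phi$ is invertible on $X_m$ for all large $m$. It is therefore Fredholm on $X$, and it is invertible on $X$ exactly when the induced operator on $X/X_m$ is invertible. In the basis $1,z,\dots,z^{m-1}$, the operator induced by $C_\phi$ is triangular with diagonal $1,\mu,\dots,\mu^{m-1}$. So $\lambda\notin\ess(C_\phi)$, and $\lambda\in\spec(C_\phi)$ if and only if $\lambda\in\{1,\mu,\mu^2,\dots\}$.

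If $0<|\lambda|^p<\Lambda$, then $|\lambda|<1$, and Lemma \ref{fred} shows that $\lambda\in\ess(C_\phi)$. Since the essential spectrum is closed and non-empty, it is the disk $\{|\lambda|^p\le\Lambda\}$, whether $\Lambda$ is positive or zero.
\end{proof}

\section{Proof of Theorem \ref{T3}}

Until the end of the proof of Lemma \ref{auto}, we assume that there is a holomorphic map $\sigma:\D\to\Ha$ such that
\begin{equation}\label{abel}
\sigma\circ\phi=\sigma+1,\qquad\sigma(z)=\sigma(z')\ \Longrightarrow\ \phi_n(z)=\phi_n(z')\text{ for some }n\ge1,
\end{equation}
and that $T=C_\phi-\lambda$ is Fredholm on $X$ for some $\lambda$ with $0<|\lambda|<1$. Our aim is to show that $\phi$ is an automorphism.

For $t\ge0$, let $u_t=e^{it\sigma}$. Then $|u_t|\le1$ and $u_t\circ\phi=e^{it}u_t$. For each $g\in X$, the map $t\mapsto u_tg$ is continuous into $X$ by dominated convergence. In the Hardy case we use here that $\sigma$ has finite radial limits almost everywhere.

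Multiplication by the non-constant function $v=u_{2\pi}$ commutes with $T$ and has no eigenvalues. It leaves the finite-dimensional space $\ker T$ invariant, so $\ker T=\{0\}$. It also acts on the finite-dimensional space $X/TX$, so there is a non-zero polynomial $Q$ with $Q(v)X\subset TX$. The formula $Sg=T^{-1}(Q(v)g)$ defines a bounded operator on $X$, and
\begin{equation}\label{S}
TSg=STg=Q(v)g,\qquad S(vg)=vSg.
\end{equation}
Set
\[
Z=vQ(v),\qquad\Omega=\{z\in\D:\ Z(z)\ne0\}.
\]
Then $Z\circ\phi=Z$, the set $\D\setminus\Omega$ is discrete, and $\phi(\Omega)\subset\Omega$. For $g\in X$, $t\ge0$ and $j\in\Z$, we define holomorphic functions on $\Omega$ by
\[
R_tg=\frac{S(u_tg)}{u_tQ(v)},\qquad L_jg=\frac1{2\pi}\int_0^{2\pi}e^{ijt}R_tg\,dt,\qquad Pg=g+\lambda L_0g.
\]

\begin{lemma}\label{ident}
The maps $g\mapsto ZL_jg$ are operators on $X$ of norm at most $\|S\|$, and $\|ZL_jg\|\to0$ as $|j|\to\infty$ for each $g\in X$. Moreover, for $n\ge1$ and $t\ge0$,
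\begin{gather}
Pg=\lambda^{1-n}(L_ng)\circ\phi_n=\lambda^{1-n}L_n(g\circ\phi_n),\label{i1}\\
(L_0g)\circ\phi_n=\lambda^nL_{-n}g,\label{i2}\\
P(u_tg)=u_tPg,\qquad P1=1.\label{i3}
\end{gather}
\end{lemma}
\begin{proof}
For $0\le t\le2\pi$ we have $ZR_tg=u_{2\pi-t}S(u_tg)$. This is a continuous $X$-valued function of $t$, of norm at most $\|S\|\|g\|$. The first two assertions follow, the second by the Riemann--Lebesgue lemma.

By \eqref{S}, $R_{t+2\pi}=R_t$ and
\begin{equation}\label{res}
e^{it}(R_tg)\circ\phi-\lambda R_tg=g=R_t(e^{it}g\circ\phi-\lambda g).
\end{equation}
We multiply by $e^{ijt}$ and integrate over $[0,2\pi]$. This gives
\[
(L_{j+1}g)\circ\phi=L_{j+1}(g\circ\phi)=
\begin{cases}Pg,&j=0,\\ \lambda L_jg,&j\ne0.\end{cases}
\]
Iterating these relations proves \eqref{i1} and \eqref{i2}.

Next, $R_{t'}(u_tg)=u_tR_{t'+t}g$. Integration in $t'$ over a period gives $L_0(u_tg)=u_tL_0g$. Finally, \eqref{res} shows that $R_t1=(e^{it}-\lambda)^{-1}$, whose mean is zero because $|\lambda|<1$. This proves \eqref{i3}.
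\end{proof}

In particular, $g\mapsto Pg(z)$ and $g\mapsto L_1g(z)$ are bounded functionals on $X$ for each $z\in\Omega$. Since $Z$ is a linear combination of functions $u_t$, we also have $P(Zg)=ZPg$.

\begin{lemma}\label{mult}
Let $f\in H^\infty$ and $g\in X$. Then
\begin{equation}\label{ideal}
P\big(fZ(g-Pg)\big)=0,
\end{equation}
and $P(fg)=Pf\cdot Pg$ on $\Omega$.
\end{lemma}
\begin{proof}
The function $h=fZ(g-Pg)=-\lambda fZL_0g$ belongs to $X$. By \eqref{i2},
\[
h\circ\phi_n=-\lambda^{n+1}(f\circ\phi_n)\,ZL_{-n}g.
\]
Then \eqref{i1} gives
\[
\|ZPh\|=|\lambda|^{1-n}\|ZL_n(h\circ\phi_n)\|\le|\lambda|^2\|S\|\,\|f\|_\infty\|ZL_{-n}g\|.
\]
The right-hand side tends to $0$, which proves \eqref{ideal}.

Let $G=ZPg\in X$. Since $Z$ is a function of $\sigma$, the set $\Omega$ is a union of fibers of $\sigma$. By \eqref{i1} and \eqref{abel}, $G$ is constant on each of these fibers. Fix $z_0\in\Omega$ with $\sigma'(z_0)\neq0$, and put
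\[
w=\sigma(z_0),\qquad\beta(\xi)=\frac{\xi-w}{\xi-\overline w},\qquad H=\frac{G-G(z_0)}{\beta\circ\sigma}.
\]
Using a local inverse of $\sigma$, we find a closed disk $\Delta$ centered at $w$ and a function $\Gamma$, holomorphic near $\Delta$, such that $G=\Gamma\circ\sigma$ on all of $\sigma^{-1}(\Delta)$. Hence $H$ is holomorphic in $\D$ and bounded on $\sigma^{-1}(\Delta)$. Outside this set, $|\beta\circ\sigma|$ is bounded below. It follows that $|H|\le C(1+|G|)$, and so $H\in X$.

For $\xi\in\Ha$,
\[
\beta(\xi)=1-2\,\mathrm{Im}\,w\int_0^\infty e^{-it\overline w}e^{it\xi}\,dt,
\]
and $|e^{-it\overline w}|$ is integrable. For $F\in X$, the corresponding integral of $u_tF$ converges in $X$. Therefore \eqref{i3} gives
\[
P\big((\beta\circ\sigma)F\big)(z_0)=\beta(w)PF(z_0)=0.
\]
We apply this with $F=fH$. Together with \eqref{ideal}, it yields
\[
Z(z_0)P(fg)(z_0)=P(fG)(z_0)=G(z_0)Pf(z_0)=Z(z_0)Pg(z_0)Pf(z_0).
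\]
The admissible points $z_0$ are dense in $\Omega$, so the proof is complete.
\end{proof}

\begin{lemma}\label{auto}
The map $\phi$ is an automorphism of $\D$.
\end{lemma}
\begin{proof}
Let $\psi=P(\id)$, where $\id(z)=z$. By Lemma \ref{mult}, $P(\id^k)=\psi^k$. Since $\|\id^k\|\le1$, the sequence $\psi(z)^k$ is bounded for each $z\in\Omega$. Hence $|\psi|\le1$, and $\psi$ extends holomorphically to $\D$. If $\psi$ were constant, then $P$ would map every polynomial, and so every element of $X$, to a constant. This is impossible because $Pu_1=u_1$. Thus $\psi$ is a non-constant self-map of $\D$, and $Pg=g\circ\psi$ for all $g\in X$, by the density of polynomials.

Taking $f=1$ and $g=\id$ in \eqref{ideal}, we find $\psi\circ\psi=\psi$. So $\psi$ is the identity on the open set $\psi(\D)$, and hence on $\D$. Now \eqref{i1} becomes $(L_1g)\circ\phi=g$ on $\Omega$.

Let $\chi=L_1(\id)$. Then $L_1(\id^k)=\chi^k$ on the open set $\phi(\Omega)$, and therefore on the connected set $\Omega$. As before, $|\chi|\le1$ and $\chi$ extends to $\D$. Since $\chi\circ\phi=\id$, the function $\chi$ is a self-map of $\D$. The Schwarz--Pick lemma then shows that $\phi$ is a hyperbolic isometry, that is, an automorphism.
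\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\mu=\phi'(\tau)\in(0,1]$. Theorem \ref{TB} shows that the spectral radius of $C_\phi$ is at most $\mu^{-s/p}$. Let $V$ be the map in Theorem \ref{TA}. If $V(z)=V(z')$, then $V(\phi_n(z))=V(\phi_n(z'))$ for all $n$. Both orbits eventually lie in $U$, so $\phi_n(z)=\phi_n(z')$ for large $n$.

Suppose first that $\phi$ is parabolic. If $V\circ\phi=V-1$, we replace $\phi$ and $V$ by $\overline{\phi(\overline z)}$ and $-\overline{V(\overline z)}$. This only reflects the spectrum and the essential spectrum in the real axis. We may thus assume that \eqref{abel} holds with $\sigma=V$. Since $\phi$ is not an automorphism, Lemma \ref{auto} gives
\begin{equation}\label{unit}
\{0<|\lambda|<1\}\subset\ess(C_\phi),
\end{equation}
and the conclusion follows by taking closures.

Suppose next that $\phi$ is hyperbolic. Then \eqref{abel} holds with $\sigma=\log V/\log(1/\mu)$, so \eqref{unit} is again valid. Both $V$ and $1/V$ take values in a half-plane, and hence belong to $A^q_\alpha$ for every $q<s$. Therefore $V^\gamma\in X$ whenever $|\mathrm{Re}\,\gamma|<s/p$. The functions $V^\gamma v^k$, $k\ge0$, where $v=e^{2\pi i\sigma}$, are linearly independent eigenfunctions of $C_\phi$ with eigenvalue $\mu^{-\gamma}$. So the annulus $\{\mu^{s/p}<|\lambda|<\mu^{-s/p}\}$ lies in $\ess(C_\phi)$. Together with \eqref{unit}, this completes the proof.
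\end{proof}

\section{Applications to punctured domains}

In this section we prove Theorem \ref{T4}. For $0\le a<\pi$, let
\[
S_a=\{w\ne0:\ |\arg w|<a\},\qquad E_a=(\Z+i\Z)\setminus\big(\overline{S_a}\cup\{0\}\big),\qquad G_a=\C\setminus E_a.
\]
It is proved in \cite[Theorem 1.3]{BK} that for $a>0$ the domain $G_a$ has Bergman number $\pi/(2a)$, the same as the sector $S_a$. We need the corresponding statement for each individual weight. Throughout, $\pi/(2a)$ means $+\infty$ if $a=0$.

For $t\in[-\pi,\pi]$, let
\[
J_a(t)=\lambda_{S_a}(e^{it})^2=\frac{(\pi/2a)^2}{\cos^2(\pi t/2a)}\quad\text{if }|t|<a,\qquad J_a(t)=+\infty\quad\text{otherwise}.
\]

\begin{lemma}\label{dens}
Let $W$ be a continuous $2\pi$-periodic function with $W<J_a$ on $[-\pi,\pi]$. Then $|w|^2\lambda_{G_a}(w)^2\ge W(\arg w)$ for all $w\in G_a$ of sufficiently large modulus.
\end{lemma}
\begin{proof}
Otherwise the inequality fails at points $R_je^{it_j}\in G_a$ with $R_j\to\infty$ and $t_j\to t$. Let $F_j$ be a universal covering map of $R_j^{-1}G_a$ with $F_j(0)=e^{it_j}$. Then $W(t_j)|F_j'(0)|^2>4$. Every point of $\C\setminus S_a$ is the limit of a sequence whose $j$-th term is omitted by $F_j$. By Montel's theorem, a subsequence converges to a holomorphic function $F$ with $W(t)|F'(0)|^2\ge4$. By Hurwitz's theorem, $F(\D)\subset S_a$. Hence $|t|<a$ and $J_a(t)|F'(0)|^2\le4$, which contradicts $W(t)<J_a(t)$.
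\end{proof}

\begin{lemma}\label{member}
Let $\alpha>-1$ and $0<q<s\pi/(2a)$. Then every holomorphic map $F:\D\to G_a$ belongs to $A^q_\alpha$.
\end{lemma}
\begin{proof}
If $a>0$, choose $s'\in(1,s)$ and $a'\in(a,\pi)$ with $q<s'\pi/(2a')$. Let $Y$ be a smooth, positive, $2\pi$-periodic function that equals $\cos^{s'}(\pi t/2a')$ on $[-a,a]$. With $\kappa=s'(s'-1)$, we have on this interval
\[
Y''+(s'\pi/2a')^2Y=\kappa J_{a'}Y.
\]
Since $J_{a'}\le J_a$, the function $W=(Y''+q^2Y)/(\kappa Y)$ satisfies $W<J_a$ everywhere. If $a=0$, the same holds with $Y=1$ and any $s'\in(1,s)$.

Let $\Psi$ be a smooth positive function on $\C$ that equals $|w|^qY(\arg w)$ for $|w|\ge1$. In that region $\Delta\Psi=\kappa W(\arg w)|w|^{-2}\Psi$. By Lemma \ref{dens},
\begin{equation}\label{barrier}
\Delta\Psi\le\kappa\lambda_{G_a}^2\Psi
\end{equation}
at the points of $G_a$ of large modulus. On bounded sets $\lambda_{G_a}$ has a positive lower bound. After adding a large constant to $\Psi$, we may therefore assume that \eqref{barrier} holds throughout $G_a$. The Schwarz--Pick lemma gives $\Delta(\Psi\circ F)\le\kappa\lambda_\D^2\,\Psi\circ F$. Consequently, the mean $M(r)$ of $\Psi\circ F$ over $|z|=r$ satisfies
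\[
(rM')'\le\kappa r\lambda_\D(r)^2M.
\]

Choose $\gamma\in(s'-1,s-1)$ and let $\Phi(r)=(1-r^2)^{-\gamma}$. For $r$ close to $1$,
\[
(r\Phi')'=\gamma(1+\gamma r^2)\,r\lambda_\D(r)^2\Phi\ge\kappa r\lambda_\D(r)^2\Phi.
\]
Thus $r(M'\Phi-M\Phi')=r\Phi^2(M/\Phi)'$ is eventually non-increasing. It follows that $(M/\Phi)'$ is bounded above near $1$, and so $M\le C\Phi$. Since $|w|^q\le C\Psi(w)$ and $\alpha-\gamma>-1$, we conclude that $F\in A^q_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $\alpha>-1$. We may assume that $\phi$ is not constant. Denote by $N_n^*$ and $M_n^*$ the quantities of Section 3 for the Hardy space, that is, for $s=1$. Take $K=\{1/2\le|w|\le2/3\}$ and $K'=\{1/4\le|w|\le1/2\}$. By \eqref{count}, on $K$ we have
\[
N_n\le(N_n^*)^s\le CM_n^*(K')^s.
\]
Hence $\Lambda_\alpha(\phi)\le\Lambda_{-1}(\phi)^s$. If $\phi_n(z)\in K$, Lemma \ref{speed} gives $\rho(0,z)\ge n\eta$. Therefore $N_n\le Ce^{-(s-1)n\eta}N_n^*$ on $K$, and $\Lambda_\alpha(\phi)\le e^{-(s-1)\eta}<1$.

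We now construct the examples. If $x=0$, take $\phi(z)=z/2$. Let $x>0$. Choose $\mu\in(0,1)$ so that $\sqrt\mu>y$, and also $\sqrt\mu>x$ if $x<1$. Define $a\in[0,\pi)$ by $\mu^{\pi/(2a)}=y$. If $x=1$, set $D=\C$. If $x<1$, define $a'\in[a,\pi)$ by $\mu^{\pi/(2a')}=x$, and set $D=S_{a'}-1$. In both cases $D$ is starlike with respect to $0$ and contains $S_a$. Let
\[
E=\bigcup_{k\ge0}\mu^{-k}E_a,\qquad G=D\setminus E.
\]
The set $E$ is closed and discrete. Thus $G$ is a hyperbolic domain, and
\[
0\in G,\qquad S_a\subset G\subset G_a,\qquad\mu G\subset G.
\]
Let $F:\D\to G$ be a universal covering map with $F(0)=0$. Lifting $\mu F$ through $F$, we obtain a self-map $\phi$ of $\D$ with $\phi(0)=0$ and $F\circ\phi=\mu F$. Then $\phi'(0)=\mu$, and $F$ is a constant multiple of the Koenigs function of $\phi$.

The map $F$ belongs to $H^q$ if and only if $|w|^q$ has a harmonic majorant in $G$. Such a majorant extends superharmonically across the discrete set $E\cap D$, so it exists if and only if $|w|^q$ has a harmonic majorant in $D$; compare \cite{KS}. Therefore $b_{-1}(F)=0$ if $x=1$, and $b_{-1}(F)=\pi/(2a')$ if $x<1$.

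For $\alpha>-1$, Lemma \ref{member} gives $b_\alpha(F)\ge s\pi/(2a)$. If $a>0$, the conformal map $((1+z)/(1-z))^{2a/\pi}$ onto $S_a$ factors through $F$, and it belongs to $A^q_\alpha$ only for $q<s\pi/(2a)$. By Theorem \ref{TB}, $b_\alpha(F)=s\pi/(2a)$. Theorem \ref{T2} now yields $\Lambda_{-1}(\phi)=x$ and $\Lambda_\alpha(\phi)=y^{\alpha+2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aba} M. Abate, \emph{Holomorphic Dynamics on Hyperbolic Riemann Surfaces}, De Gruyter, Berlin, 2023.

\bibitem{AL} R. Aron and M. Lindstr\"om, \emph{Spectra of weighted composition operators on weighted Banach spaces of analytic functions}, Israel J. Math. \textbf{141} (2004), 263--276.

\bibitem{BK} D. Betsakos and N. Karamanlis, \emph{On the Bergman number of hyperbolic domains}, arXiv:2607.14265.

\bibitem{BS} P. S. Bourdon and J. H. Shapiro, \emph{Mean growth of Koenigs eigenfunctions}, J. Amer. Math. Soc. \textbf{10} (1997), 299--325.

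\bibitem{CZRP} M. D. Contreras, F. J. Cruz-Zamorano and L. Rodr\'iguez-Piazza, \emph{The Bergman and the growth numbers of domains and hyperbolic geometry}, arXiv:2607.17845.

\bibitem{Cow81} C. C. Cowen, \emph{Iteration and the solution of functional equations for functions analytic in the unit disk}, Trans. Amer. Math. Soc. \textbf{265} (1981), 69--95.

\bibitem{Cow83} C. C. Cowen, \emph{Composition operators on $H^2$}, J. Operator Theory \textbf{9} (1983), 77--106.

\bibitem{CM94} C. C. Cowen and B. D. MacCluer, \emph{Spectra of some composition operators}, J. Funct. Anal. \textbf{125} (1994), 223--251.

\bibitem{CMbook} C. C. Cowen and B. D. MacCluer, \emph{Composition Operators on Spaces of Analytic Functions}, CRC Press, Boca Raton, 1995.

\bibitem{CM98} C. C. Cowen and B. D. MacCluer, \emph{Some problems on composition operators}, Contemp. Math. \textbf{213} (1998), 17--25.

\bibitem{Kam} H. Kamowitz, \emph{The spectra of composition operators on $H^p$}, J. Funct. Anal. \textbf{18} (1975), 132--150.

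\bibitem{KS} Y. C. Kim and T. Sugawa, \emph{Hardy spaces and unbounded quasidisks}, Ann. Acad. Sci. Fenn. Math. \textbf{36} (2011), 291--300.

\bibitem{MS} B. D. MacCluer and K. Saxe, \emph{Spectra of composition operators on the Bloch and Bergman spaces}, Israel J. Math. \textbf{128} (2002), 325--354.

\bibitem{Nor} E. A. Nordgren, \emph{Composition operators}, Canad. J. Math. \textbf{20} (1968), 442--449.

\bibitem{PC} P. Poggi-Corradini, \emph{The Hardy class of K\oe nigs maps}, Michigan Math. J. \textbf{44} (1997), 495--507.

\bibitem{Pom} Ch. Pommerenke, \emph{On the iteration of analytic functions in a halfplane, I}, J. London Math. Soc. (2) \textbf{19} (1979), 439--447.

\bibitem{Sha} J. H. Shapiro, \emph{The essential norm of a composition operator}, Ann. of Math. (2) \textbf{125} (1987), 375--404.

\bibitem{Zhe} L. Zheng, \emph{The essential norms and spectra of composition operators on $H^\infty$}, Pacific J. Math. \textbf{203} (2002), 503--510.

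\bibitem{Zhu} K. Zhu, \emph{Operator Theory in Function Spaces}, 2nd ed., Amer. Math. Soc., Providence, 2007.

\end{thebibliography}

\end{document}
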